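\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cliff}{Cliff}
\title[A uniform Brill--Noether bound in arbitrary rank]{A uniform Brill--Noether bound in arbitrary rank and applications to Mercat's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that every semistable vector bundle \(E\) of slope at most \((\frac12-\varepsilon)(g-1)\) on a very general complex curve of genus \(g\ge g_0(\varepsilon)\) satisfies
\[h^0(E)\le \varepsilon^{-1/\varepsilon}\rk E.\]
Moreover, the lower bound for the slope predicted by the Brill--Noether number holds in all ranks up to a factor \(4+o(1)\). The proof compares the first Laplace eigenvalue of the curve with the energy of a weighted sum of projectors onto the osculating flag of a space of sections. As an application, we determine the order of growth of the higher rank Clifford indices of a very general curve: all of them lie between \((\frac18-o(1))g\) and \(\frac12g\). We also prove an asymptotic form of Mercat's conjecture for small slopes.
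\end{abstract}
\maketitle

\section{Introduction}
Brill--Noether theory asks how many sections a semistable vector bundle \(E\) of rank \(r\), degree \(d\), and slope \(\mu=d/r\) can have on a smooth projective complex curve \(X\) of genus \(g\ge 2\). Write \(h=h^0(E)\) and assume \(h>0\). The expected dimension \(r^2(g-1)+1-h(h-d+r(g-1))\) of the locus of such bundles is positive exactly if
\begin{align}\label{equ_expected}
\mu\ge (g-1)\left(1-\frac rh\right)+\frac hr.
\end{align}
For line bundles on a general curve, the locus is empty whenever its expected dimension is negative, by Griffiths and Harris \cite{GH80}. In higher rank this is false, and it is a basic open problem how far \eqref{equ_expected} can fail.

In this note we bound the failure by constants which depend neither on the rank nor on the genus. The term \emph{very general} is made precise in Section \ref{sec_general}.
\begin{Thm}\label{mainthm}
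For every \(\varepsilon\in(0,\frac12)\) there is a \(g_0\) with the following property. Let \(X\) be a very general curve of genus \(g\ge g_0\), and let \(E\) be a semistable bundle on \(X\) of arbitrary rank \(r\), degree \(d\), and slope \(\mu\), with \(h=h^0(E)>0\).
\begin{enumerate}[label=(\alph*)]
\item We have \(\mu\ge (\frac14-\frac{\varepsilon^2}2)(g-1)(1-\frac rh)\).
\item If \(\mu\le(\frac12-\varepsilon)(g-1)\), then \(h\le\varepsilon^{-1/\varepsilon}r\).
\item If \(\mu\le\frac18\varepsilon^{1/\varepsilon}(g-1)\), then \(h\le r+\frac{2d}{(1-2\varepsilon)(g-1)}\).
\item If \(\mu\le g-1\), then \(h\le C\frac{rg}{\log g}\) for an absolute constant \(C\).
\end{enumerate}
\end{Thm}
Clifford's theorem gives \(h/r\le 1+\mu/2\) for \(0\le\mu\le 2g-2\), see \cite{BGN97}. For slopes growing linearly with the genus, the strongest earlier bound we know that is uniform in the rank is due to Feyzbakhsh and Li \cite{FL21}. For a smooth curve generating the Picard group of a K3 surface, and hence for a very general curve, they proved
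\[\frac hr<1+\frac{g\mu^2}{4(g-1)^2}+\frac1g\qquad\text{if }\mu\le g-1.\]
At slope \(g/3\) this allows \(h/r\) to be about \(g/36\). By part (b), the ratio is in fact bounded, as \eqref{equ_expected} predicts.

Parts (a)--(c) come from inequalities which hold on every curve. Let \(\lambda_1(X)\) denote the first positive Laplace eigenvalue of the hyperbolic metric on \(X\).
\begin{Thm}\label{thm_spectral}
Let \(X\) be any curve of genus \(g\ge2\), and let \(E\) be a semistable bundle of rank \(r\) and slope \(\mu\le k(g-1)\), with \(h=h^0(E)>0\).
\begin{enumerate}[label=(\alph*)]
\item We have \(\lambda_1(X)\left(1-\frac rh\right)\le k\).
\item If \(0<k<\frac12\), then \(\lambda_1(X)\left(1-\frac43\left(\frac rh\right)^{1-2k}\right)\le k(1-k)\).
\end{enumerate}
\end{Thm}
Part (a) is a small extension of known estimates. For line bundles it is due to Yang--Yau \cite{YY80} and Bourguignon--Li--Yau \cite{BLY94}. For globally generated bundles with stable Gieseker point it is due to Arezzo--Ghigi--Loi \cite{AGL07}. In large genus \(\lambda_1(X)\) is at most \(\frac14+o(1)\), so part (a) says nothing for \(k>\frac14\). Part (b) doubles this range.

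To prove it, we choose a suitable subspace \(V\subseteq H^0(E)\) and filter the trivial bundle by the order of vanishing,
\[V\otimes\mathcal O_X=N_0\supseteq N_1\supseteq N_2\supseteq\cdots.\]
For any inner product on \(V\), the projectors \(P_j\) onto the \(N_j\) are pairwise orthogonal for the Dirichlet form, and their energies are the numbers \(-\deg N_j\). For the canonical linear system these relations were shown by Wilms \cite[Proposition 5.1]{Wil26}, and his computation carries over. We apply the Poincar\'e inequality to
\[\Phi=I-\sum_{j\ge1}(b_j-b_{j+1})P_j,\qquad b_j=\frac{\Gamma(j+k-1)}{\Gamma(k)\Gamma(j)}.\]
For line bundles, Ros \cite{Ros22} and Karpukhin--Vinokurov \cite{KV22} used the first two terms of such a sum to bound \(\lambda_1\). Theorem \ref{mainthm} (a)--(c) then follows by semicontinuity from the existence of curves with \(\lambda_1\) close to \(\frac14\). Part (d) uses curves of large systole instead.

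We now turn to the applications. For \(g\ge4\), Lange and Newstead \cite{LN10} defined the Clifford index of rank \(r\) by
\[\Cliff_r(X)=\min\left\{\mu(E)-\frac{2h^0(E)}{r}+2\right\},\]
where \(E\) runs over the semistable bundles of rank \(r\) with \(\mu(E)\le g-1\) and \(h^0(E)\ge2r\). Thus \(\gamma=\Cliff_1(X)\le\frac{g-1}2\) is the classical Clifford index, and direct sums of a line bundle show that \(\Cliff_r(X)\le\gamma\). Mercat's conjecture \cite{Mer02} predicts that \(\Cliff_r(X)=\gamma\) for all \(r\), and that semistable bundles satisfy
\begin{align}\label{equ_mercat}
h-r\le\frac{d-r}{\gamma+1}\qquad\text{if }1\le\mu\le\gamma+2.
\end{align}
Bakker and Farkas \cite{BF18} proved \(\Cliff_2(X)=\gamma\) for general curves, while Farkas and Ortega \cite{FO12} found counterexamples on K3 surfaces. For the curves on K3 surfaces mentioned above, Feyzbakhsh and Li \cite{FL21} showed that
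\[\Cliff_r(X)=\tfrac2r(g-1)-\tfrac2r\left\lfloor\tfrac gr\right\rfloor\qquad\text{if }g\ge r^2\ge4,\]
and that \(\inf_r\Cliff_r(X)\) is asymptotic to \(2\sqrt g\). For a very general curve this left the order of \(\inf_r\Cliff_r(X)\) anywhere between \(\sqrt g\) and \(g\). The following corollary settles it.
\begin{Cor}\label{cor_clifford}
Let \(\eta>0\). If \(g\) is large in terms of \(\eta\), a very general curve \(X\) of genus \(g\) satisfies
\[\left(\tfrac18-\eta\right)g\le\Cliff_r(X)\le\tfrac{g-1}2\qquad\text{for all }r\ge1.\]
\end{Cor}
\begin{proof}
Let \(E\) be as in the definition of \(\Cliff_r(X)\). Parts (a) and (d) of Theorem \ref{mainthm} give
\[\mu-\frac{2h}r\ge\left(\frac18-\frac{\varepsilon^2}4\right)(g-1)-\frac{2Cg}{\log g}.\]
It suffices to fix \(\varepsilon\) with \(\varepsilon^2<\eta\) and to take \(g\) large.
\end{proof}
In particular, for each \(r\ge15\) and large \(g\), the index \(\Cliff_r\) of a very general curve is larger than that of these curves on K3 surfaces. For small slopes we reach the conjectured coefficient in \eqref{equ_mercat}.
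\begin{Cor}\label{cor_mercat}
For every \(\eta>0\) there is a \(\delta>0\) with the following property. On a very general curve of sufficiently large genus \(g\), every semistable bundle with \(\delta^{-1}\le\mu\le\delta(g-1)\) satisfies
\[h-r\le(1+\eta)\frac{d-r}{\gamma+1}.\]
\end{Cor}
\begin{proof}
We have \(d-r\ge(1-\delta)d\) and \(\gamma+1\le\frac{g+1}2\). If \(\delta\le\frac18\varepsilon^{1/\varepsilon}\), Theorem \ref{mainthm} (c) yields
\[h-r\le\frac{g+1}{(1-2\varepsilon)(1-\delta)(g-1)}\cdot\frac{d-r}{\gamma+1}.\]
The first factor is at most \(1+\eta\) if \(\varepsilon\) and \(\delta\) are small and \(g\) is large.
\end{proof}
These results determine orders of magnitude, but not the optimal constants. The inequality \eqref{equ_expected} suggests the value \(1\) in place of \(\frac14\) and \(\frac12\) in Theorem \ref{mainthm} (a) and (b), and the value \(\frac12\) in place of \(\frac18\) in Corollary \ref{cor_clifford}. We do not prove this.

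\section{The Dirichlet form and the spectral gap}
We fix notation and state the two results from hyperbolic geometry that we need. Let \(X\) be a curve of genus \(g\ge2\). Its hyperbolic area is \(4\pi(g-1)\), and we write \(\nu\) for the area measure normalized to total mass \(1\).

Let \(V\) be a finite-dimensional Hermitian vector space. For smooth maps \(A,B\) from \(X\) to the Hermitian endomorphisms of \(V\), we put
\[\mathcal D(A,B)=\frac{i}{2\pi}\int_X\tr(\partial A\wedge\overline\partial B).\]
This form is symmetric by Stokes' theorem. In a local coordinate \(z=x+iy\), the Hilbert--Schmidt norms of \(\partial_zA\) and \(\partial_{\bar z}A=(\partial_zA)^*\) agree. Hence the integrand of \(\mathcal D(A,A)\) equals
\[\frac1\pi\|\partial_zA\|^2\,dx\,dy=\frac1{4\pi}\left(\|\partial_xA\|^2+\|\partial_yA\|^2\right)dx\,dy.\]
The variational characterization of \(\lambda_1(X)\), applied to each matrix entry, therefore gives
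\begin{align}\label{equ_poincare}
\mathcal D(A,A)\ge(g-1)\lambda_1(X)\left(\int_X\tr(A^2)\,d\nu-\tr\left(\Big(\int_XA\,d\nu\Big)^2\right)\right).
\end{align}

\begin{Thm}\label{thm_input}
\begin{enumerate}[label=(\alph*)]
\item For every \(\eta>0\) and every sufficiently large \(g\), there is a closed hyperbolic surface of genus \(g\) with \(\lambda_1\ge\frac14-\eta\).
\item There is a \(c>0\) such that for every sufficiently large \(g\), there is a closed hyperbolic surface of genus \(g\) with systole at least \(c\log g\).
\end{enumerate}
\end{Thm}
Part (a) was first obtained along a sequence of genera by Hide and Magee \cite{HM23}. For all large \(g\) it follows from the work of Anantharaman and Monk \cite{AM25}, and also from that of Magee, Puder, and van Handel \cite{MPH25}. Part (b) is due to Liu and Petri \cite{LP23}; see also Katz and Sabourau \cite{KS25}.

\section{The osculating flag}
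We attach a flag of subbundles to a space of sections and compute \(\mathcal D\) on its projectors. Throughout Sections 3 and 4, \(E\) is a semistable bundle on \(X\) of rank \(r\) and slope \(\mu\le k(g-1)\), and \(V\subseteq H^0(E)\) is a subspace of dimension \(n>0\). In particular, \(k\ge0\).

Set \(N_0=V\otimes\mathcal O_X\). For \(j\ge1\), let \(N_j=N_j(V)\) be the kernel of the evaluation map from \(V\otimes\mathcal O_X\) to the bundle of \((j-1)\)-jets of \(E\). As the kernel of a map of vector bundles on a curve, it is a subbundle. To describe it locally, choose a basis \(s_1,\dots,s_n\) of \(V\), a coordinate \(z\), and a holomorphic frame of \(E\). A local section \(\sigma=\sum_ac_a\otimes s_a\) of \(\mathcal O_X\otimes V\) lies in \(N_j\) exactly if
\begin{align}\label{equ_jets}
\sum_{a=1}^nc_a(z)s_a^{(i)}(z)=0\qquad\text{for }0\le i<j.
\end{align}
The fiber \(N_j(x)\) is contained in the space of sections in \(V\) vanishing to order at least \(j\) at \(x\), with equality for all but finitely many \(x\). In particular, \(N_j=0\) for large \(j\). We write
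\[r_j=r_j(V)=\rk(N_{j-1}/N_j),\qquad\text{so that}\qquad\sum_{j\ge1}r_j=n.\]
\begin{Lem}\label{lem_flag}
For all \(j\ge1\) we have
\begin{enumerate}[label=(\alph*)]
\item \(\frac{d}{dz}N_j\subseteq N_{j-1}\),
\item \(r\ge r_j\ge r_{j+1}\),
\item \(-\deg N_j\le(g-1)\sum_{i=1}^jr_i(k+2i-2)\).
\end{enumerate}
\end{Lem}
\begin{proof}
Let \(\sigma\) be a local section of \(N_j\). Differentiating \eqref{equ_jets} gives
\[\sum_ac_a's_a^{(i)}=-\sum_ac_as_a^{(i+1)}\qquad\text{for }0\le i<j.\]
The right-hand side vanishes for \(i<j-1\), which is (a). For \(i=j-1\) we see that \(\sigma'\in N_j\) if and only if \(\sigma\in N_{j+1}\). Thus differentiation induces locally an injective \(\mathcal O_X\)-linear map \(N_j/N_{j+1}\to N_{j-1}/N_j\), and \(r_{j+1}\le r_j\).

The kernel of the projection from \((i-1)\)-jets to \((i-2)\)-jets is \(E\otimes K_X^{i-1}\). Hence \(N_{i-1}/N_i\) is a subsheaf of this bundle, and \(r_i\le r\). The bundle is semistable of slope at most \((g-1)(k+2i-2)\), so
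\[\deg(N_{i-1}/N_i)\le(g-1)r_i(k+2i-2).\]
Summing over \(i\le j\) and using \(\deg N_0=0\), we obtain (c).
\end{proof}

Now equip \(V\) with any Hermitian inner product, and let \(P_j(x)\) be the orthogonal projector onto \(N_j(x)\). The next proposition and its proof follow \cite[Section 5]{Wil26}, where the canonical system is treated.
\begin{Pro}\label{pro_energy}
We have \(\mathcal D(P_j,P_j)=-\deg N_j\), and \(\mathcal D(P_i,P_j)=0\) for \(i\ne j\).
\end{Pro}
\begin{proof}
The first identity is the Chern--Weil formula for a holomorphic subbundle of a trivial Hermitian bundle; see \cite[Lemma 5.3]{Wil26} for the computation.

For the second, we may assume \(i<j\). Applying \(\overline\partial\) to the equation \(P_i\sigma=\sigma\), for local holomorphic sections \(\sigma\) of \(N_i\), shows that \((\overline\partial P_i)P_i=0\). The adjoint of the same identity for \(j\) is \(P_j\partial P_j=0\). Differentiating \(P_j^2=P_j\) then gives \(\partial P_j=(\partial P_j)P_j\).

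For a local holomorphic section \(\sigma\) of \(N_j\), we have \((\partial P_j)\sigma=(I-P_j)\partial\sigma\). This takes values in \(N_{j-1}\subseteq N_i\) by Lemma \ref{lem_flag} (a). Therefore \(\partial P_j=P_i\partial P_j\), and
\[\tr(\partial P_j\wedge\overline\partial P_i)=\tr\left(\partial P_j\wedge(\overline\partial P_i)P_i\right)=0.\qedhere\]
\end{proof}

\section{Balanced inner products}
We choose the subspace and the inner product so that a weighted sum of the projectors has scalar mean. Fix real numbers \(1=b_1\ge b_2\ge\cdots\) tending to \(0\), and put \(a_j=b_j-b_{j+1}\). For a subspace \(V\subseteq H^0(E)\), we define its weight by
\begin{align}\label{equ_weight}
\tau(V)=\sum_{j\ge1}b_jr_j(V)=\dim V-\sum_{j\ge1}a_j\rk N_j(V).
\end{align}
This section proves the following inequality.
\begin{Pro}\label{pro_main}
Every non-zero subspace \(U\subseteq H^0(E)\) contains a non-zero subspace \(V\) such that \(\frac{\tau(V)}{\dim V}\le\frac{\tau(U)}{\dim U}\) and
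\[\lambda_1(X)\left(\sum_{j\ge1}r_jb_j^2-\frac{\tau(V)^2}{\dim V}\right)\le\sum_{j\ge1}a_j^2\sum_{i=1}^jr_i(k+2i-2),\]
where \(r_j=r_j(V)\).
\end{Pro}
We need a center of mass lemma of Kempf--Ness type. Lemmas of this kind are standard in eigenvalue estimates, see \cite{BLY94,AGL07,BG13}. We include the proof for our weighted flag.
\begin{Lem}\label{lem_balanced}
Let \(n=\dim V>0\), and assume that \(\frac{\tau(W)}{\dim W}>\frac{\tau(V)}n\) for all subspaces \(0\ne W\subsetneq V\). Then \(V\) has an inner product for which \(\sum_ja_j\int_XP_j\,d\nu\) is a scalar matrix.
\end{Lem}
\begin{proof}
We may assume \(n\ge2\). Fix a reference inner product. For a positive Hermitian endomorphism \(H\) and a subspace \(N\subseteq V\), let \(\det(H|N)\) be the determinant of the form \(\langle H\cdot,\cdot\rangle\) in an orthonormal basis of \(N\). On the set of \(H\) with \(\det H=1\), consider the continuous function
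\[\Psi(H)=\sum_{j\ge1}a_j\int_X\log\det(H|N_j(x))\,d\nu(x).\]
The sum is finite, since \(N_j=0\) for large \(j\). We claim that \(\Psi\) attains its minimum.

Let \(A\) be a traceless Hermitian endomorphism of norm \(1\), with eigenvalues \(\alpha_1\le\dots\le\alpha_n\). Choose a corresponding orthonormal eigenbasis, and let \(W_i\) be the span of its first \(i\) vectors. If \(p_J\) are the normalized Pl\"ucker coordinates of \(N\) in this basis, then
\[\det(e^{tA}|N)=\sum_J|p_J|^2\exp\Big(t\sum_{i\in J}\alpha_i\Big).\]
The logarithm of this expression is convex in \(t\) and bounded in absolute value by \(n|t|\). Taking an echelon basis of \(N\), we find
\[\lim_{t\to\infty}\frac{\log\det(e^{tA}|N)}t=\sum_{i=1}^n\alpha_i\big(\dim(N\cap W_i)-\dim(N\cap W_{i-1})\big).\]

For all but finitely many \(x\), we have \(\dim(N_j(x)\cap W_i)=\rk N_j(W_i)\). Put \(\theta_i=\tau(W_i)-\frac in\tau(V)\). Then \(\theta_0=\theta_n=0\), and the other \(\theta_i\) are positive by assumption. Dominated convergence, Equation \eqref{equ_weight}, and \(\tr A=0\) give
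\[\lim_{t\to\infty}\frac{\Psi(e^{tA})}t=-\sum_{i=1}^n\alpha_i(\theta_i-\theta_{i-1})=\sum_{i=1}^{n-1}(\alpha_{i+1}-\alpha_i)\theta_i>0.\]
So for each \(A\) there is a \(t>0\) with \(\Psi(e^{tA})>0=\Psi(I)\). This inequality persists for nearby \(A\) by continuity, and for larger \(t\) by convexity. Since the set of such \(A\) is compact, \(\Psi\) is positive outside a compact set. This proves the claim.

Take a minimizer as the new reference inner product. This changes \(\Psi\), as a function of the inner product, only by a constant. Differentiating \(\Psi(e^{tA})\) at \(t=0\) now gives \(\sum_ja_j\int_X\tr(AP_j)\,d\nu=0\) for every traceless Hermitian \(A\). The lemma follows.
\end{proof}
\begin{proof}[Proof of Proposition \ref{pro_main}]
The ratio \(\tau(V)/\dim V\) takes finitely many values on the non-zero subspaces of \(U\), because \(N_j(V)\subseteq N_j(U)=0\) for large \(j\). Let \(V\) be a minimizer of smallest dimension \(n\). It satisfies the hypothesis of Lemma \ref{lem_balanced}, and we equip it with the inner product found there.

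The endomorphism \(\Phi=I-\sum_ja_jP_j\) acts by \(b_j\) on \(N_{j-1}\cap N_j^\perp\). Thus \(\tr\Phi=\tau(V)\) and \(\tr\Phi^2=\sum_jr_jb_j^2\) at every point. The mean of \(\Phi\) is scalar, so it equals \(\frac{\tau(V)}nI\). By \eqref{equ_poincare} and Proposition \ref{pro_energy},
\[(g-1)\lambda_1(X)\left(\sum_jr_jb_j^2-\frac{\tau(V)^2}n\right)\le\mathcal D(\Phi,\Phi)=-\sum_ja_j^2\deg N_j.\]
We conclude by Lemma \ref{lem_flag} (c).
\end{proof}

\section{The main result for curves with a spectral gap}
We prove Theorem \ref{thm_spectral} by two choices of the weights. Afterwards we deduce Theorem \ref{mainthm} (a)--(c) for curves with \(\lambda_1\) close to \(\frac14\).

\begin{proof}[Proof of Theorem \ref{thm_spectral} (a)]
Take \(b_1=1\) and \(b_j=0\) for \(j\ge2\). Then \(\tau(U)=r_1(U)\) is the rank of the subsheaf of \(E\) generated by \(U\). The inequality of Proposition \ref{pro_main} becomes \(\lambda_1(X)(r_1-r_1^2/\dim V)\le kr_1\). Since \(r_1>0\), we obtain
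\begin{align}\label{equ_subspace}
\lambda_1(X)\left(1-\frac{r_1(U)}{\dim U}\right)\le k\qquad\text{for all }0\ne U\subseteq H^0(E).
\end{align}
The assertion follows by taking \(U=H^0(E)\) and using \(r_1(U)\le r\).
\end{proof}

For part (b), let \(0<k<\frac12\), and define the weights by
\[b_1=1,\qquad b_{j+1}=\frac{j+k-1}j\,b_j.\]
They are positive and decreasing, and so are the differences \(a_j=(1-k)b_j/j\). By induction on \(l\) and the log-convexity of the Gamma function,
\begin{align}\label{equ_T}
T_l:=\sum_{j=1}^lb_j=\frac{l+k-1}k\,b_l=\frac{\Gamma(l+k)}{\Gamma(1+k)\Gamma(l)}\le\kappa\, l^k,\qquad\kappa=\frac1{\Gamma(1+k)}.
\end{align}
In particular, \(b_l\le T_l/l\) tends to \(0\). Since \(\Gamma>0.88\) on \([1,2]\), we have \(\kappa^2<\frac43\).
\begin{Lem}\label{lem_hardy}
Let \(r_1\ge r_2\ge\dots\ge0\) be integers with finite sum \(n>0\). Then
\begin{enumerate}[label=(\alph*)]
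\item \(\sum_ja_j^2\sum_{i=1}^jr_i(k+2i-2)\le k(1-k)\sum_jr_jb_j^2\),
\item \(\sum_jr_jb_j\le\kappa\, r_1^{1-k}n^k\).
\end{enumerate}
\end{Lem}
\begin{proof}
Put \(m_l=r_l-r_{l+1}\ge0\). The sequence \((r_j)\) is the sum over \(l\) of \(m_l\) copies of the sequence consisting of \(l\) ones followed by zeros. Both sides of (a) are linear, so it suffices to treat one such sequence.

Set \(w_j=\sum_{i=1}^j(k+2i-2)=j(j+k-1)\). By \eqref{equ_T}, we have \(w_ja_j=k(1-k)T_j\). Since \(a_j\le a_{\min(j,l)}\), we get
\begin{align*}
\sum_{j\ge1}a_j^2w_{\min(j,l)}&\le k(1-k)\sum_{j\ge1}a_jT_{\min(j,l)}\\
&=k(1-k)\sum_{i=1}^lb_i\sum_{j\ge i}a_j=k(1-k)\sum_{i=1}^lb_i^2.
\end{align*}
This is (a). For (b), note that \(\sum_lm_l=r_1\) and \(\sum_llm_l=n\). By \eqref{equ_T} and the concavity of \(t\mapsto t^k\),
\[\sum_jr_jb_j=\sum_lm_lT_l\le\kappa\sum_lm_ll^k\le\kappa\, r_1(n/r_1)^k.\qedhere\]
\end{proof}

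\begin{proof}[Proof of Theorem \ref{thm_spectral} (b)]
Apply Proposition \ref{pro_main} to \(U=H^0(E)\). For the resulting subspace \(V\), write
\[n=\dim V,\qquad\beta=\frac{\tau(V)}n,\qquad S=\sum_jr_jb_j^2\ge r_1.\]
By Lemma \ref{lem_flag} (b), we may apply Lemma \ref{lem_hardy} (a), which yields
\begin{align}\label{equ_gap}
\lambda_1(X)\left(1-\frac{n\beta^2}S\right)\le k(1-k).
\end{align}
Lemma \ref{lem_hardy} (b), applied to \(V\) and to \(U\), gives the two bounds
\[\beta\le\kappa\left(\frac{r_1}n\right)^{1-k},\qquad\beta\le\frac{\tau(U)}h\le\kappa\left(\frac rh\right)^{1-k}.\]
Using them in this order, together with \(1-2k>0\), we find
\[\frac{n\beta^2}S\le\frac n{r_1}\beta^2\le\kappa^{\frac1{1-k}}\beta^{\frac{1-2k}{1-k}}\le\kappa^2\left(\frac rh\right)^{1-2k}.\]
Inserting this into \eqref{equ_gap} and using \(\kappa^2<\frac43\) finishes the proof.
\end{proof}

\begin{Pro}\label{pro_gap}
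Let \(\varepsilon\in(0,\frac12)\). The statements (a), (b), and (c) of Theorem \ref{mainthm} hold on every curve \(X\) with \(\lambda_1(X)\ge\frac14-\frac{\varepsilon^2}2\).
\end{Pro}
\begin{proof}
Statement (a) follows from Theorem \ref{thm_spectral} (a) if \(h\ge r\), and from \(\mu\ge0\) otherwise.

For (b), take \(k=\frac12-\varepsilon\), so that \(k(1-k)=\frac14-\varepsilon^2\). Theorem \ref{thm_spectral} (b) gives
\[\frac43\left(\frac rh\right)^{2\varepsilon}\ge1-\frac{\frac14-\varepsilon^2}{\frac14-\frac{\varepsilon^2}2}\ge2\varepsilon^2.\]
Hence \(h/r\le\varepsilon^{-1/\varepsilon}\).

For (c), write \(M=\varepsilon^{-1/\varepsilon}\). We may assume \(h>r\). Let \(N\) be the kernel of the evaluation map \(H^0(E)\otimes\mathcal O_X\to E\), and let \(\rho\ge h-r\) be its rank. Since \(E\) is semistable and \(\mu\ge0\), the image of the evaluation map has degree at most \(d\). So \(-\deg N\le d\). Let \(F\subseteq N\) be the first step of the Harder--Narasimhan filtration. Then \(F^\vee\) is semistable of slope at most \(d/\rho\).

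Suppose that (c) fails. Then \(d/\rho<(\frac12-\varepsilon)(g-1)\), and (b) gives \(h^0(F^\vee)\le M\rk F\). The inclusion \(F\subseteq H^0(E)\otimes\mathcal O_X\) induces a linear map \(H^0(E)^\vee\to H^0(F^\vee)\). Let \(U\subseteq H^0(E)\) be the annihilator of its kernel. Then \(F\subseteq U\otimes\mathcal O_X\) and \(\dim U\le M\rk F\). As \(F\) maps to zero in \(E\), we obtain
\[r_1(U)\le\dim U-\rk F\le\left(1-\tfrac1M\right)\dim U.\]
Now \eqref{equ_subspace} shows that \(\frac\mu{g-1}\ge\frac{\lambda_1(X)}M>\frac1{8M}\). This contradicts the hypothesis of (c).
\end{proof}

\section{The main result for very general curves}\label{sec_general}
It remains to prove statement (d) on one curve of each large genus, and then to pass to very general curves. The first step is the familiar sub-mean value bound for a Bergman kernel.
\begin{Lem}\label{lem_systole}
Let \(\ell\) be the systole of \(X\). Every semistable bundle \(E\) of rank \(r\) and slope \(\mu\le g-1\) satisfies
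\[h^0(E)\le\frac{r(g-1)}{2\log\cosh(\ell/4)}.\]
\end{Lem}
\begin{proof}
By a Jordan--H\"older filtration, we may assume that \(E\) is stable. By the Narasimhan--Seshadri theorem in the form of \cite{Don83}, \(E\) has a Hermitian metric whose curvature is a constant multiple of the hyperbolic area form times the identity.

Fix \(x\in X\), and uniformize \(X\) by the unit disc with \(0\) lying over \(x\). Put \(k=\frac\mu{g-1}\le1\). The pulled-back metric becomes flat after division by \((1-|z|^2)^k\). Hence there is a holomorphic frame in which a section \(s=(f_1,\dots,f_r)\) has norm
\[|s|^2=(1-|z|^2)^k\sum_{a=1}^r|f_a|^2.\]
The disc \(|z|<\tanh(\ell/4)\) embeds in \(X\), and \(|f_a|^2\) is subharmonic. The \(L^2\)-norm for the hyperbolic area therefore satisfies
\[\|s\|^2\ge4\pi|f_a(0)|^2\int_0^{\tanh^2(\ell/4)}(1-t)^{k-2}\,dt\ge8\pi\log\cosh(\ell/4)\,|f_a(0)|^2.\]
This bounds the norm of each of the \(r\) linear forms \(s\mapsto f_a(0)\). For an orthonormal basis \(s_1,\dots,s_h\) of \(H^0(E)\), it follows that
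\[\sum_{i=1}^h|s_i(x)|^2\le\frac r{8\pi\log\cosh(\ell/4)}.\]
Integration over \(X\), which has area \(4\pi(g-1)\), gives the lemma.
\end{proof}

For integers \(r\ge1\), \(d\), and \(n\ge1\), let \(Z(r,d,n)\subseteq\mathcal M_g\) be the set of curves carrying a semistable bundle of rank \(r\) and degree \(d\) with at least \(n\) independent sections. The following fact is well known.
\begin{Lem}\label{lem_closed}
The set \(Z(r,d,n)\) is Zariski closed.
\end{Lem}
\begin{proof}
Using a level structure, choose a smooth family of curves over a variety \(B\) such that \(B\to\mathcal M_g\) is finite and surjective. Semistable bundles of rank \(r\) and degree \(d\) on the fibers form a bounded family. Semistability is an open condition, and \(h^0\ge n\) is a closed one. So the preimage of \(Z(r,d,n)\) in \(B\) is constructible.

By Langton's theorem \cite{Lan75}, a semistable bundle on the generic fiber of a smooth projective curve over a discrete valuation ring extends to a bundle with semistable special fiber. The number of sections cannot drop under this specialization. Hence the preimage is closed, and so is its image in \(\mathcal M_g\).
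\end{proof}

We call a curve \emph{very general} if it lies outside the countable union of those sets \(Z(r,d,n)\) which differ from the irreducible variety \(\mathcal M_g\).
\begin{proof}[Proof of Theorem \ref{mainthm}]
By Theorem \ref{thm_input}, there is a \(g_0\) depending only on \(\varepsilon\) such that every genus \(g\ge g_0\) contains a curve \(X_1\) with \(\lambda_1(X_1)\ge\frac14-\frac{\varepsilon^2}2\) and a curve \(X_2\) with systole at least \(c\log g\).

Let \(E\) be a bundle as in the theorem on a very general curve of genus \(g\). Then \(Z(r,d,h)=\mathcal M_g\). So both \(X_1\) and \(X_2\) carry semistable bundles of rank \(r\) and degree \(d\) with at least \(h\) sections. Each of the statements (a)--(d) remains true when the number of sections is decreased. Hence (a), (b), and (c) follow from Proposition \ref{pro_gap} applied to \(X_1\), and (d) follows from Lemma \ref{lem_systole} applied to \(X_2\).
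\end{proof}

\end{document}
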